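# Plane branches and the explicit local Langlands correspondence in positive characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $F$ be a local field of odd characteristic $p$. We construct, from its type, the Langlands parameter of every totally wild cuspidal representation of $\mathrm{GL}_n(F)$, with no restriction on dimension or conductor. The bijection between endo-classes over $F$ and orbits of irreducible representations of the wild inertia group thereby becomes explicit in all cases. We first show that a totally ramified simple character is given by a logarithmic formula, attached to a plane branch over the Witt vectors. In these terms, we compute the wild part of the local constant of any pair of totally ramified cuspidal representations with distinct endo-classes. We deduce that Laumon's local Fourier transform acts on types as the Legendre transformation of branches. A Euclidean algorithm then builds the parameter from one character of the parameter field.

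**Contents.** 1. Branches. 2. Simple characters. 3. Local constants of pairs. 4. Tame operations. 5. The local Fourier transform. 6. Comparison. 7. The Langlands parameter.

**1.** Let $F$ be a non-Archimedean local field, with Weil group $\mathcal W_F$ and wild inertia group $\mathcal P_F$. Write $\pi\mapsto{}^L\pi$ for the Langlands correspondence, from irreducible cuspidal representations of the groups $\mathrm{GL}_n(F)$ to irreducible representations of $\mathcal W_F$. By Bushnell–Kutzko [11], $\pi$ is induced from a concrete representation $\Lambda$, built on a simple character $\theta$. The problem is to write down ${}^L\pi$ in terms of these data.

Bushnell and Henniart have isolated the essential case. The endo-class $\Theta$ of $\theta$ determines the orbit ${}^L\Theta$ of irreducible components of ${}^L\pi|\mathcal P_F$, and
$$\Theta\longmapsto{}^L\Theta \tag{A}$$
is a bijection from endo-classes to $\mathcal W_F\backslash\widehat{\mathcal P}_F$. In [7], they reconstruct the whole correspondence, up to a tame character, from the *totally wild* case, in which ${}^L\pi|\mathcal P_F$ is irreducible. That case is taken there as given. We solve it when $F$ has odd characteristic.

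**2.** Beyond the essentially tame theory [5], little has been known. Kutzko, Henniart and Mœglin treat dimension $p$ in [21], [15], [25]. Representations of Swan conductor one are described in [6] and [18]. For Carayol representations, those of Swan conductor prime to $p$, the paper [9] determines the ramification structure of ${}^L\pi$ but does not construct it. In dimension 3 and characteristic 3, Ueda [29] has recently obtained the parameter as the local Fourier transform of a tamely induced representation. His construction is the closest antecedent of ours.

In all of these wild cases, $\theta$ comes, up to twist, from a minimal element. That is only the first step of the Bushnell–Kutzko hierarchy. We treat every step.

**3.** From now on, $F=k((t))$, where $k$ is finite of odd characteristic $p$. Let $R$ be the ring of Witt vectors of $k$ and put $\mathbf F=R((t))$. A *branch* is a monic polynomial $f\in\mathbf F[X]$ defining a totally ramified extension $\mathbf E=\mathbf F[\beta]$, subject to an equisingularity condition (1.1). Its reduction modulo $p$ is a field $E/F$. Write $\mathrm{ct}$ for the constant term of a series, and put $\mathbf e(z)=\exp(2\pi i\,\mathrm{Tr}(z)/p)$, with the trace taken to $\mathbb Q_p$.

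**Theorem 1.** *For a branch $f$, the formula*
$$\theta_f(\bar x)=\mathbf e\big(\mathrm{ct}\,\mathrm{tr}(\beta\log x)\big)$$
*defines a simple character with parameter field $E$. Every totally ramified endo-class is the endo-class $\Theta_f$ of some $\theta_f$.*

Here $x$ is a suitable lift of $\bar x$ (2.4). The branch is found from the simple character by finitely many successive approximations.

**4.** We discard tame information by working modulo the group
$$\Gamma=\{z\in\mathbb C^\times: z^j\in\mathbb Q(\mu_j)\text{ for some $j\ge1$ prime to }p\},$$
writing $\equiv$ for congruence modulo $\Gamma$. This group contains the Gauss sums of finite fields of characteristic $p$, but no non-trivial root of unity of $p$-power order.

Let $\pi$ be a cuspidal representation of $\mathrm{GL}_n(F)$ containing $\theta_f$, where $n=\deg f$. Its inducing representation $\Lambda$ defines a homomorphism $\chi:E^\times\to\mathbb C^\times/\Gamma$ (3.3). If $\dim\Lambda=1$, this is just $\Lambda|E^\times$. We call $(f,\chi)$ a *presentation* of $\pi$, and also of ${}^L\pi$. Any two distinct totally ramified endo-classes come from a pair of branches that is *regular* in the sense of 1.4.

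**Theorem 2.** *Let $\pi_i$ have presentation $(f_i,\chi_i)$, of degree $n_i$, where $(f_1,f_2)$ is regular. Relative to $\psi=\mathbf e\circ\mathrm{ct}$,*
$$\varepsilon(\pi_1\times\check\pi_2,\tfrac12,\psi)\equiv\frac{\chi_2(f_1(\beta_2))}{\chi_1(f_2(\beta_1))}\ \psi\big(n_2\,\mathrm{tr}\,\beta_1-n_1\,\mathrm{tr}\,\beta_2\big). \tag{B}$$

Earlier formulas for local constants of pairs concern representations with the same simple character [27], or hold modulo roots of unity of $p$-power order [4]. Those roots of unity are what (B) computes.

**5.** Let $\mathcal F$ be Laumon's local Fourier transform $\mathcal F^{(0,\infty')}$ [22]. It takes representations of $\mathcal W_F$ to representations of the Weil group of a second field $\hat F=k((\hat t))$. Given a presentation $(f,\chi)$ with $\beta\ne0$, put $\hat t=t/\beta\in\mathbf E$. Let $\hat f$ be the minimal polynomial of $\beta$ over $R((\hat t))$, and set
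$$\hat\chi(z)=\chi(z)\,\mathbf e(\mathrm{Res}\,\beta\,dz/z),\qquad z\in E^\times .$$

**Theorem 3.** *A representation $\sigma$ has presentation $(f,\chi)$ if and only if $\mathcal F\sigma$ has presentation $(\hat f,\hat\chi)$.*

**6.** Suppose $\sigma$ has dimension $p^a>1$ and Swan conductor $m$ not divisible by $p^a$. The dimension $p^a+m$ of $\mathcal F\sigma$ is then divisible by a smaller power of $p$. Iterating, we reach our main result.

**Theorem 4.** *Let $\pi$ be a totally wild cuspidal representation of $\mathrm{GL}_{p^a}(F)$, with presentation $(f,\chi)$. The rules of 7.1 yield a representation*
$$\Sigma=\xi_0\otimes\mathcal F^{-1}\mathrm{Ind}\big(\xi_1\otimes\mathcal F^{-1}\mathrm{Ind}(\cdots\mathcal F^{-1}\mathrm{Ind}\,\xi_j)\big),\qquad j\le a,$$
*in which the inductions are tame and the $\xi_i$ are explicit characters of subfields of $E$. The parameter ${}^L\pi$ is the unique twist of $\Sigma$, by a $\Gamma$-valued character, whose determinant is the central character of $\pi$.*

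This gives the bijection (A) for every endo-class over $F$ (7.2). We prove nothing for $p=2$ or in characteristic zero. For representations that are not totally wild, we do not evaluate the tame character left over in [7]. The existence of the correspondence [23] is used throughout.

**7.** Several of the ideas have a history. Henniart [16] used the local Fourier transform to lower wild dimension, in order to count Galois representations. The formula for $\hat\chi$ is modelled on the stationary phase formulas of Fu [14] and Abbes–Saito [1] for monomial representations, although our proof does not use them.

Section 1 is a version over $R$ of MacLane's theory of key polynomials [24]. Section 2 proves Theorem 1. Its formula combines the orbit method with Witt's residue formula [30], and Zink [31] has used polynomials as parameters in a related way.

Section 3 proves Theorem 2. It uses covers to control an intertwining operator, as in [12], [10], [19], along with the flags of [3], [27]. The picture of vectors localized at a point of a coadjoint orbit [26] guided the argument.

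Section 4 deals with twisting and tame induction. In section 5, we show that the two sides of (B) transform alike under $\mathcal F$. Section 6 deduces Theorem 3 by testing against representations of smaller dimension, and section 7 gives the algorithm.

## Background and notation

Let $q=|k|$ and $K=R[1/p]$. The notation $R((u))$ means $R[[u]][1/u]$. Its units are the series with leading coefficient in $R^\times$. A bar denotes reduction modulo $p$; we omit it when no confusion can arise.

Let $\Omega$ be the algebraic closure of $K((t))$, a field of Puiseux series. Let $v$ be its $t$-adic valuation, so that $v(t)=1$ and $v(p)=0$. The *distance* between $x,y\in\Omega$ is $-v(x-y)$, and $D(x,\rho)$ is the set of points at distance at most $\rho$ from $x$. Let $\log:\Omega^\times\to\Omega$ be the homomorphism that vanishes on monomials $ct^j$ and is given by the usual series on principal units.

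The group $\Gamma$ is countable. It contains $\mathbb Q^\times$, $q^{1/2}$ and the roots of unity of order prime to $p$. It has no $p$-torsion, while $\mathbb C^\times/\Gamma$ has no torsion prime to $p$. Local constants are taken at $s=\frac12$, relative to $\psi$. The reciprocity map takes geometric Frobenius elements to prime elements.

A *normed module* is a free module of finite rank with a function $\nu$ such that $\nu(\sum a_jx_j)=\min(v(a_j)+\nu(x_j))$, for some basis $(x_j)$. Such a basis is called orthogonal. We write $\mathrm{gr}$ for the associated graded module and $\mathrm{in}\,x$ for the leading term of $x$. In the endomorphism ring $A$, we put $A_j=\{\nu\ge j\}$ and $A_{j+}=\{\nu>j\}$.

Notation for simple characters follows [11]. An endo-class is *totally ramified* if its parameter fields are. We use the following facts, in which $\mathbb A$ is the ultrametric of [8] §5.

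* **(F1)** Realize two endo-classes on one hereditary order, of period $e$. Their distance $\mathbb A$ is $j/e$, where $j\ge0$ is the least integer such that the restrictions of the realizations to $H^{1+j}$ intertwine. These restrictions are then conjugate, by [11] (3.5.11).
* **(F2)** For fixed $\tau$ and fixed $\dim\sigma$, the conductor $\mathrm{sw}(\sigma\otimes\check\tau)$ is a strictly increasing function of the distance $\mathbb A$ between the endo-classes of $\sigma$ and $\tau$ ([10], [8]).
* **(F3)** If $T/F$ is tame and $\Theta^T$ is a $T/F$-lift of $\Theta$, then ${}^L\Theta$ is the $\mathcal W_F$-orbit containing ${}^L\Theta^T$ ([7] 6.2).

## 1. Branches

This section is elementary. We compute valuations in the residue characteristic zero field $\Omega$, and keep track of which elements are units over $R$.

**1.1.** Let $f\in\mathbf F[X]$ be monic of degree $n$. Put $\mathbf E=\mathbf E_f=\mathbf F[X]/(f)$, and let $\beta$ be the image of $X$.

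**Definition.** The polynomial $f$ is a *branch* if:

* (B1) $\mathbf E=R((u))$, for an element $u$ such that $t\in u^nR[[u]]^\times$;
* (B2) there are monic $p_j\in\mathbf F[X]$ of degree $j$, $0\le j<n$, such that the $p_j(\beta)$ are units with valuations distinct modulo $\mathbb Z$;
* (B3) distinct roots of $f$ are at positive distance;
* (B4) either $\beta=0$, or $\beta$ is a unit with $v(\beta)<0$.

The $p_j(\beta)$ form an orthogonal basis of $\mathbf E$. Thus $E=\mathbf E/p\mathbf E=F[\bar\beta]$ is totally ramified of degree $n$ over $F$. It may be inseparable.

Let $r(f)$ be the least distance between two roots, with $r(f)=\infty$ if $n=1$. Put $r^+(f)=-v(\beta)$ if $n=1$ and $\beta\neq0$, and $r^+(f)=r(f)$ otherwise.

Put $\delta(f)=v(p_{n-1}(\beta))$, and let $\mathrm{lc}_f:\mathbf E\to\mathbf F$ give the coefficient of $\beta^{n-1}$. This map lowers valuations by at most $\delta(f)$, and takes units of valuation $\delta(f)$ into $R[[t]]^\times$. Euler's formula is the first of the relations
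$$\mathrm{lc}_f(z)=\mathrm{tr}\big(z/f'(\beta)\big),\qquad \mathrm{in}\,f'(\beta)=n\cdot\mathrm{in}\,p_{n-1}(\beta). \tag{1.1.1}$$
It shows that $v(f'(\beta))=\delta(f)$, and the second relation follows from $\mathrm{lc}_f(f'(\beta))=n$.

**1.2.** Let $\phi$ satisfy (B1) and (B2), with degree $d$ and a root $\gamma$. Define the Gauss valuation of $\phi$, of radius $\rho$, by $\nu_\rho(g)=\min\{v(g(x)):x\in D(\gamma,\rho)\}$, for $g\in\mathbf F[X]$.

Suppose $\rho<r(\phi)$. The discs about the $d$ roots are then disjoint and conjugate. A non-zero $g\in\mathbf F[X]$ of degree $<d$ therefore has no zero in $D(\gamma,\rho)$, so its leading term is constant there. The leading term $Y$ of $\phi$ is that of $\phi'(\gamma)(X-\gamma)$. Hence
$$\mathrm{gr}\,\mathbf F[X]=(\mathrm{gr}\,\mathbf E_\phi)[Y],\qquad \deg Y=\mu=\delta(\phi)-\rho. \tag{1.2.1}$$
In other words, $\nu_\rho(\sum g_j\phi^j)=\min(v(g_j(\gamma))+j\mu)$ when all $\deg g_j<d$.

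**1.3.** Suppose also that $\rho$ is rational, and let $e$ be the order of $\mu$ modulo $\frac1d\mathbb Z$. Say that $f$ *arises from* $(\phi,\rho)$ if
$$f=\phi^e+\sum_{j<e}g_j\phi^j,\qquad \deg g_j<d,$$
where $g_0(\gamma)$ is a unit of valuation $e\mu$ and $v(g_j(\gamma))>(e-j)\mu$ for $0<j<e$. The leading term of $f$ is then $Y^e+\mathrm{in}\,g_0$. So $f$ has $e$ roots in $D(\gamma,\rho)$, at distance exactly $\rho$ from $\gamma$ and from each other.

**Proposition.**

1. *If $\phi$ is a branch and $0<\rho<r^+(\phi)$, any $f$ arising from $(\phi,\rho)$ is a branch, and $r^+(f)\ge\rho$.*
2. *Every branch $f$ of degree $n>1$ arises in this way, with $e>1$ and $\rho=r(f)$.*

*Proof.* (1) The graded ring of $\mathbf F[X]/(f)$ is $(\mathrm{gr}\,\mathbf E_\phi)[Y]/(Y^e+\mathrm{in}\,g_0)$. Its degrees fill $\frac1{de}\mathbb Z$, and each homogeneous component is spanned over $R$ by a unit. This gives (B1). The products $p_j\phi^a$, with $j<d$ and $a<e$, give (B2), and (B3) has been noted. The leading term of $\beta$ is that of $\gamma$ if $\gamma\ne0$, and is $Y$ otherwise. This gives (B4).

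(2) At first we use only (B1) and (B2). The valuation of $p_j(\beta)$ is the largest one taken by a monic polynomial of degree $j$, so it does not depend on choices. Let $d<n$ be the largest integer such that the $v(p_j(\beta))$, $j<d$, represent $\frac1d\mathbb Z/\mathbb Z$. Put $\phi=p_d$, choosing $\phi=X$ if $d=1$ and $v(\beta)\notin\mathbb Z$. The number $\mu=v(\phi(\beta))$ has order $e>1$ modulo $\frac1d\mathbb Z$. The products $p_j\phi^a$ show that $de$ has the property defining $d$, so $de=n$.

Let $g,h$ have degree $<d$, and write $gh=g_1\phi+g_2$ with $\deg g_i<d$. At $\beta$, the term $g_1\phi$ is zero or has valuation outside $\frac1d\mathbb Z$. So $gh$ and $g_2$ have the same leading term. Thus $g\mapsto v(g(\beta))$ defines a valuation on $\mathbf F[X]/(\phi)$, with graded ring $R[u^{\pm e}]$, and $\phi$ satisfies (B1) and (B2).

Expand $f$ in powers of $\phi$. The non-zero terms $g_j(\beta)\phi(\beta)^j$ have valuations distinct modulo $\frac1d\mathbb Z$, and their sum is the unit $-\phi(\beta)^e$. The conditions on the $g_j$ follow.

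Put $\rho=\delta(\phi)-\mu$. If $d>1$ then, by induction, $\phi$ has an expansion of the same kind, with data $e',\mu'$, and $\delta(\phi)-r(\phi)=e'\mu'$. That expansion gives $\mu\ge e'\mu'$. Equality is impossible, as $e'\mu'\in\frac1d\mathbb Z$. Hence $\rho<r(\phi)$, and so
$$r(f)=\rho=v(p_{d-1}(\beta))-v(p_d(\beta)). \tag{1.3.1}$$
Finally, (B3) for $f$ implies (B3) for $\phi$. If $\phi\neq X$, then $\gamma$ and $\beta$ have the same leading term. This gives (B4) for $\phi$, and $\rho<r^+(\phi)$. ∎

Iterating, we get the *keys* $\phi_0,\phi_1,\dots,f$ of $f$, of degrees $1=d_0<d_1<\dots<n$. Those other than $f$ are *proper*. We take the $p_j$ to be the monomials $\prod\phi_l^{a_l}$, $0\le a_l<d_{l+1}/d_l$, in the proper keys. The valuations of $t$ and of the proper keys at $\beta$ generate $v(\mathbf E^\times)$.

The *key of radius* $\rho>0$ is the last $\phi_i$ with $\rho<r(\phi_i)$. It has the same Gauss valuation $\nu_\rho$ as $f$, and the leading terms of the later keys are monic in $\mathrm{in}\,\phi_i$. So the $p_j$ are orthogonal for every $\nu_\rho$.

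**1.4.** The *distance* between branches $f_1,f_2$ is the least distance between their roots. The pair is *regular* if this distance is positive and $f_2(\beta_1)$ is a unit. The second condition says that the resultant is a unit, so it is symmetric. The first is automatic if the degrees differ, by 1.2.

**Lemma.** *Let $(f_1,f_2)$ be regular, at distance $\rho$. For the Gauss valuation of $f_1$ of any radius $\rho'\in(0,\rho]$, the leading terms of $f_1$ and $f_2$ generate the unit ideal of $\mathrm{gr}\,\mathbf F[X]$. If $\rho'=\rho$ and $\phi$ is the key of $f_1$ of radius $\rho$, then $\mathrm{in}\,f_i$ is monic in $\mathrm{in}\,\phi$, of degree $n_i/\deg\phi$.*

*Proof.* The quotient $\mathrm{gr}\,\mathbf F[X]/(\mathrm{in}\,f_1)$ is free of rank $n_1$ over $R[t^{\pm1}]$. No root of $f_2$ is at distance $<\rho'$ from a root of $f_1$. The two leading terms therefore have no common factor over $K$, and $\mathrm{in}\,f_2$ acts injectively on the quotient. Its determinant is then the leading term of the resultant, which is a unit. For the last assertion, the roots of each $f_i$ are shared equally among the discs of radius $\rho$ about the roots of $\phi$. ∎

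**1.5.** We use two kinds of base extension $\mathbf T/\mathbf F$, with reduction $T/F$. The first is unramified, and we then put $\ell=1$. The second is $\mathbf T=R((t_1))$, where $t=ct_1^\ell$, $c\in R^\times$ and $\ell\ne p$ is prime.

If $\ell$ is prime to $n$, put $\mathbf E^T=\mathbf E\otimes_{\mathbf F}\mathbf T$. If the prime $\ell$ divides $n$, Hensel's lemma lets us choose $c$ and $t_1$ with $t_1\in\mathbf E$; we do so, and put $\mathbf E^T=\mathbf E$. Let $f^T$ be the minimal polynomial over $\mathbf T$ of $\ell\beta\in\mathbf E^T$. The factor $\ell$ keeps the form $\beta\,dt/t$ unchanged.

**Lemma.** *The polynomial $f^T$ is a branch over $\mathbf T$, with ring $\mathbf E^T$.*

*Proof.* Only (B2) needs attention, and we may ignore the factor $\ell$. If $\ell$ is prime to $n$, the same $p_j$ serve. Otherwise, let $f$ arise from $(\phi,r(f))$, with $e>1$. If $\ell\nmid d$, use the $p_j\phi^a$ with $j<d$ and $a<e/\ell$.

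If $\ell\mid d$, then $\mathrm{in}\,t_1$ lies in $\mathrm{gr}\,\mathbf E_\phi$, so Hensel's lemma embeds $\mathbf T$ compatibly in $\mathbf E_\phi$. Let $\phi_T$ be the minimal polynomial of $\gamma$ over $\mathbf T$. By induction it satisfies (B2), with polynomials $p^T_j$. Neither these nor $\phi/\phi_T$ have a zero in $D(\gamma,r(f))$, so they have the same leading terms at $\beta$ as at $\gamma$. The element $\phi_T(\beta)$ divides the unit $\phi(\beta)$, and its valuation is congruent to $\mu$ modulo $\frac1d\mathbb Z$. The products $p_j^T\phi_T^a$, $a<e$, give (B2). ∎

**1.6.** Let $f\ne X$ be a branch, with $v(\beta)=-m/n$. Introduce a variable $\hat t$ and set $X=t/\hat t$. The series $t^m\hat t^nf(t/\hat t)$ lies in $R[[t,\hat t]]$ and is congruent to $t^{n+m}$ modulo $\hat t$. Weierstrass preparation gives a monic $\hat f\in R((\hat t))[X]$, of degree $n+m$, such that
$$X^mf(X)=\Upsilon_f\,\hat f(X),\qquad \Upsilon_f\in1+\hat t\,R[[t,\hat t]]. \tag{1.6.1}$$
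We call $\hat f$ the *Legendre transform* of $f$. For $f=X$, put $m=0$ and $\hat f=X$.

**Proposition.** *For $f\neq X$, the polynomial $\hat f$ is a branch over $R((\hat t))$. Its ring is $\mathbf E$, with $\hat t=t/\beta$ and the same element $\beta$.*

*Proof.* The unit $t/\beta$ has order $n+m$ in $u$, and $\hat f(\beta)=0$. Put $h=\gcd(n,m)$. Consider the proper keys $\phi_l$ other than $X$. The first of them, if there is one, has degree $n/h$. The orders at $\beta$ of their monomials represent $\mathbb Z/h\mathbb Z$.

Put $m_l=md_l/n$. By (1.6.1), $\hat\phi_l$ has degree $d_l(n+m)/n$, and $\hat\phi_l(\beta)$ is a unit of order $\mathrm{ord}\,\phi_l(\beta)-mm_l$. The monomials $X^a\prod\hat\phi_l^{a_l}$, with $a<(n+m)/h$, therefore take each degree $<n+m$ once. Their values are units with orders distinct modulo $n+m$. This proves (B1) and (B2).

Condition (B4) is clear. For (B3), apply (1.3.1). If $h=1$, it gives $(n+m)r(\hat f)=m$. If $h>1$, both orders in (1.3.1) are lowered by $mm_l$, where $\phi_l$ is the last proper key. Thus $(n+m)r(\hat f)=nr(f)$. ∎

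## 2. Simple characters

We define groups and characters directly over $R$. The construction is more general than Theorem 1 requires, because section 3 needs to vary the norm.

**2.1.** Fix a branch $\phi$, with keys $\phi_0,\dots,\phi_i=\phi$, and a number $\rho$ with $0<\rho<r(\phi)$. Put $\mathbf E_l=\mathbf E_{\phi_l}$. Put $r_l=r(\phi_{l+1})$ for $-1\le l<i$, and $r_i=\rho$.

Let $f$ be monic of degree $a\deg\phi$, with leading term monic of degree $a$ in $Y=\mathrm{in}\,\phi$. Identify $V=\mathbf F[X]/(f)$ with the polynomials of degree $<\deg f$, and give it the norm $\nu_\rho$. Let $\mathbf E_i$ act on the coefficients of $\phi$-expansions. This makes $V$ a normed $\mathbf E_i$-module. Let $\gamma_i$ be the action of the generator of $\mathbf E_i$, and let $\beta$ be multiplication by $X$. Division by $\phi$ gives
$$\beta=\gamma_i+C_i\circ\mathrm{lc}_\phi. \tag{2.1.1}$$
Here $\mathrm{lc}_\phi$ acts on each coefficient, and $C_i\in\mathrm M_a(\mathbf E_i)$ is the companion matrix of the $\phi$-expansion of $f$. We write $\mathrm{in}\,C_i$ for its component of degree $\deg Y$, which acts on $\mathrm{gr}\,V$ as $Y$.

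We call $(V,\beta)$ a *cyclic datum*. A *datum* is an orthogonal sum of cyclic ones, for the same $(\phi,\rho)$, with a constant added to the norm of each summand. It is *generic* if the leading terms of the various $f$ are pairwise comaximal.

Take a datum, and put $A=\mathrm{End}_{\mathbf F}V$ and $\mathfrak t=\mathbf F[\beta]$. Each $\mathbf E_{l+1}$ is itself a cyclic datum for $(\phi_l,r_l)$. So we obtain successive actions of the $\mathbf E_l$ on $V$, with
$$\gamma_{l+1}=\gamma_l+C_l\circ\mathrm{lc}_{\phi_l},\qquad\beta-\gamma_l\in A_{-r_l}.$$
Let $B_l=\mathrm{End}_{\mathbf E_l}V$, so that $B_0=A$. The map $g\mapsto\mathrm{lc}(zg)\cdot1$ has trace $\mathrm{lc}(z)$, whence
$$\mathrm{tr}(C_l\circ\mathrm{lc}_{\phi_l}\circ x)=\mathrm{lc}_{\phi_l}\big(\mathrm{tr}_{B_l}(C_lx)\big),\qquad x\in B_l. \tag{2.1.2}$$

If $l<i$, the centralizer of $\mathrm{in}\,C_l$ in $\mathrm{gr}\,\bar B_l$ is $\mathrm{gr}\,\bar B_{l+1}$, since $\mathrm{in}\,C_l$ generates $\mathrm{gr}\,\mathbf E_{l+1}$ over $\mathrm{gr}\,\mathbf E_l$. For a generic datum, the same holds for $l=i$ on setting $B_{i+1}=\mathfrak t$. Indeed, $\mathrm{gr}\,V$ is then cyclic over $(\mathrm{gr}\,\mathbf E_i)[\mathrm{in}\,C_i]=\mathrm{gr}\,\mathfrak t$.

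**2.2.** We need one commutator estimate.

**Lemma.** *Let $f$ be a branch, and let $x$ be an $\mathbf F$-endomorphism of a normed $\mathbf E_f$-module, or of its reduction. If $\nu([\beta,x])>\nu(x)-r(f)$, then $\mathrm{in}\,x$ is the leading term of an $\mathbf E_f$-linear map.*

*Proof.* Assume $n>1$. Let $\deg g<n$, and view $\Delta_g=(g(X)-g(X'))/(X-X')$ in $\mathbf E\otimes_{\mathbf F}\mathbf E$. The graded ring of this tensor product is reduced. The norm of $\Delta_g$ is therefore the least of its valuations at pairs of roots of $f$.

Each of these valuations is at least $v(g(\beta))+r(f)$. For distinct roots this is clear. For equal roots it holds because $g$ has no zero at distance $<r(f)$ from $\beta$. Now $[g(\beta),x]$ is obtained by applying $\Delta_g$ to $[\beta,x]$, so its norm exceeds $v(g(\beta))+\nu(x)$. Thus $\mathrm{in}\,x$ commutes with $\mathrm{gr}\,\mathbf E$. ∎

**2.3.** For a datum and a real number $a$, define
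$$\mathfrak J(a)=\sum_{j\ge\rho/2}\{x\in A_{a+j}:[\beta,x]\in A_{a-j}\}. \tag{2.3.1}$$
Put $\mathfrak J=\mathfrak J(0)$ and $\mathfrak H=\bigcup_{a>0}\mathfrak J(a)$. These lattices depend only on $\beta$, $\rho$ and the norm. Write $\mathrm{tr}_\beta(x)=\mathrm{ct}\,\mathrm{tr}(\beta x)$ and $\langle x,y\rangle=\mathrm{tr}_\beta(xy-yx)$.

**Proposition.**

1. *We have $\mathfrak J(a)\mathfrak J(b)\subset\mathfrak J(a+b+\rho/2)$. If $a+b>0$, then $\langle\mathfrak J(a),\mathfrak J(b)\rangle=0$.*
2. *We have $\mathfrak J(a)=\sum_{l\le i}B_l\cap A_{a+r_l/2}$. If $r_l\le2j<r_{l-1}$, then $\mathrm{gr}_{a+j}\mathfrak J(a)=\mathrm{gr}_{a+j}B_l$. In particular, $\mathfrak J(a)\cap pA=p\mathfrak J(a)$.*
3. *For a generic datum, the orthogonal of $\bar{\mathfrak H}$ in $\bar A$ is $\bar{\mathfrak J}+\bar{\mathfrak t}$.*

*Proof.* (1) Let $x$ and $y$ lie in the terms of (2.3.1) of indices $j$ and $j'$, and suppose $j\ge j'$. Then $xy$ and $yx$ lie in the term of index $j$ in $\mathfrak J(a+b+j')$. Also $\langle x,y\rangle=-\mathrm{ct}\,\mathrm{tr}(x[\beta,y])$, which vanishes if $a+b+j-j'>0$.

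(2) Since $\beta-\gamma_l\in A_{-r_l}$, the lattice $B_l\cap A_{a+r_l/2}$ lies in the term of index $r_l/2$. Conversely, let $x\in\mathfrak J(a)\cap A_{a+j}$, with $r_l\le2j<r_{l-1}$. Write $x$ as a sum according to (2.3.1), and let $x'$ collect the terms of index $\le j$. Then $x-x'\in A_{(a+j)+}$, and $x'$ itself lies in the term of index $j$. So $[\gamma_l,x']\in A_{a-j}$, and 2.2 Lemma puts the class of $x$ in $\mathrm{gr}_{a+j}B_l$. Subtracting and repeating proves the first two assertions. The third follows, as $\mathrm{gr}\,B_l$ is an $R$-direct summand of $\mathrm{gr}\,A$.

(3) It is enough to show that an element $\bar x\in\bar{\mathfrak J}(a)$ orthogonal to $\bar{\mathfrak J}(-a)$ lies in $\bar{\mathfrak J}(a+\epsilon)+\bar{\mathfrak t}$, for some $\epsilon>0$. For, the jumps of the filtration are discrete by (2), and we may iterate.

Write $x=\sum x_l$, with $x_l\in B_l\cap A_{a+r_l/2}$. Let $y\in B_l\cap A_{-a+r_l/2}$. By the proof of (1) and by (2.1.2),
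$$\langle x,y\rangle=\langle x_l,y\rangle=\mathrm{ct}\,\mathrm{lc}_{\phi_l}\mathrm{tr}_{B_l}\big([C_l,x_l]\,y\big). \tag{2.3.2}$$
The trace pairing on $\mathrm{gr}\,\bar B_l$ is perfect, so the class of $\bar x_l$ commutes with $\mathrm{in}\,C_l$. It therefore lies in $\mathrm{gr}\,\bar B_{l+1}$. After changing the lift, $x_l=x'+x''$, where $x'\in B_{l+1}\cap A_{a+r_l/2}$ and $x''\in A_{a+r_l/2+2\epsilon}$. The element $x'$ lies in $\mathfrak J(a+\epsilon)$ or in $\mathfrak t$. As $[\beta,x'']\in A_{a-r_l/2}$, we also have $x''\in\mathfrak J(a+\epsilon)$. ∎

**2.4.** Put $J=1+\bar{\mathfrak J}$ and $H=1+\bar{\mathfrak H}$. For $x\in1+\mathfrak J$, define
$$\theta(\bar x)=\mathbf e(\mathrm{tr}_\beta\log x).$$
Only finitely many terms of the logarithmic series contribute.

**Lemma.** *The function $\theta$ is well defined on $J$, and*
$$\theta(xy)=\theta(x)\,\theta(y)\,\mathbf e\big(\tfrac12\langle x-1,y-1\rangle\big).$$
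*In particular, it is a character of $H$. It is normalized by the reduction of any automorphism of $V$ that commutes with $\beta$ and shifts the norm by a constant.*

*Proof.* In the Campbell–Hausdorff series, each term of degree at least 3 is a combination of commutators of $\mathfrak J$ with $\mathfrak H$, and $\mathrm{tr}_\beta$ kills these. The displayed relation therefore holds on $1+\mathfrak J$. Two lifts of $\bar x$ differ by some $y\in1+p\mathfrak J$, and $\log y\in p\mathfrak J$. As $p$ is odd, the two lifts give the same value. The last assertion is clear. ∎

**2.5.** Let $f$ be a branch. Let $V$ be a normed $\mathbf E_f$-module whose set of norm values is a group $\frac1e\mathbb Z$. Then $\mathfrak a=\bar A_0$ is a hereditary order, and $\bar A_{j/e}$ is the power $\mathfrak p^j$ of its radical. View $V$ as a datum for $(f,\rho)$, with $\rho$ very small, and write $\theta_f$ for the resulting character of $H$.

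Suppose a second branch $\phi$ acts on the same normed module through $\gamma$, with $\beta-\gamma\in A_{-s}$. The proof of 2.3 Proposition (2) shows that $\mathfrak J(a)\cap A_{a+s/2}$ is the sum of the terms of (2.3.1) with $j\ge s/2$. Those terms are the same for $\beta$ and $\gamma$. The two lattices $\mathfrak H\cap A_{(s/2)+}$ are therefore equal, and on them
$$\theta_f(1+x)=\theta_\phi(1+x)\,\psi\big(\mathrm{tr}\,(\beta-\gamma)x\big). \tag{2.5.1}$$

**Proposition.** *If $f\ne X$, the element $\bar\beta$ defines a simple stratum on $\mathfrak a$. We have $H=H^1(\bar\beta,\mathfrak a)$, $J=J^1(\bar\beta,\mathfrak a)$ and $\theta_f\in\mathcal C(\mathfrak a,\bar\beta)$. The endo-class $\Theta_f$ of $\theta_f$ does not depend on $V$.*

*Proof.* In degree one, $\theta_f$ factors through the determinant and everything is clear. Otherwise, let $\phi$ be the last proper key, acting through $\gamma$. By 2.2 Lemma, $k_0(\bar\beta,\mathfrak a)\le-e\,r(f)$. The projector onto one $\mathbf E_\phi$-summand of $V$ commutes with $\gamma$, while its leading term is not $\mathrm{gr}\,E$-linear. So equality holds. The non-zero $\bar\gamma_l$ thus form a defining sequence for $\bar\beta$, and 2.3 Proposition (2) identifies the groups with those of [11] §3.1.

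The definitions [11] (3.2.1), (3.2.3) impose three conditions.

* The character must be stable under the $E$-linear automorphisms normalizing $\mathfrak a$. These lift, so 2.4 Lemma applies.
* On $E$-linear elements, it must factor through the determinant over $E$. This follows from $\mathrm{tr}\log=\log\det$.
* On $H^{1+[e\,r(f)/2]}$, it must equal $\theta_0\psi_{\beta-\gamma}$, with $\theta_0\in\mathcal C(\mathfrak a,\bar\gamma)$, or with $\theta_0=1$ if $\gamma=0$. This follows from (2.5.1) and induction.

Finally, the restriction of $\theta_f$ to the automorphism group of one summand $\mathbf E_f$ of $V$ is given by the same formula. That restriction is the transfer of $\theta_f$, by [2] (10.9). ∎

For $f=X$, the character $\theta_f$ is trivial.

**2.6.** We complete the proof of Theorem 1.

**Proposition.** *Let $\Theta$ be totally ramified of degree $n$. Let $\phi$ be a branch of degree $d\mid n$, and suppose that $s=\mathbb A(\Theta,\Theta_\phi)$ satisfies $0<s<r^+(\phi)$. There is a branch $\phi^+=\phi^a+g$ arising from $(\phi,s)$, of degree dividing $n$, such that $\mathbb A(\Theta,\Theta_{\phi^+})<s$. Only the class of $\mathrm{in}\,g$ modulo $p$ matters.*

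*Proof.* Take a normed $\mathbf E_\phi$-module $V$ of $\mathbf F$-rank $n$, with norm values $\frac1n\mathbb Z$, and let $B=\mathrm{End}_{\mathbf E_\phi}V$. The order $\mathfrak a$ is minimal, so it carries a realization $\theta$ of $\Theta$. Put $j=ns$. By (F1), we may assume $\theta=\theta_\phi$ on $H^{1+j}$. The two groups $H^j$ then coincide, by [11] (3.5.9). So $\theta|H^j$ lies in the set $\mathcal X$ of characters $\theta_\phi\psi_c$, $c\in\mathfrak p^{-j}$.

We quote two facts, both trivial if $d=1$. The intertwining of $\theta_\phi|H^{1+j}$ is $\mathcal U\bar B^\times\mathcal U$, for a certain subgroup $\mathcal U$ of $1+\mathfrak p$, by [11] (3.3.2). This group permutes $\mathcal X$, and two elements of $\mathcal X$ are $\mathcal U$-conjugate exactly when they agree on $1+\bar B\cap\mathfrak p^j$, by [11] (3.3.9) and (1.4.10).

For $x\in\bar B\cap\mathfrak p^j$, write
$$(\theta/\theta_\phi)(1+x)=\psi\big(\mathrm{lc}_\phi\,\mathrm{tr}_B(\bar Cx)\big),$$
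where $\bar C\in\mathrm{gr}\,\bar B$ has degree $\mu=\delta(\phi)-s$. Since $\mathbb A(\Theta,\Theta_\phi)=s$, we have $\bar C\ne0$. A prime element of a parameter field of $\theta$ normalizes $\theta$. It therefore lies in $\mathcal U\Pi\,\mathcal U$, for some $\Pi\in\bar B^\times$ that shifts the norm by $1/n$. It follows that $\bar C$ commutes with $\mathrm{in}\,\Pi$.

The module $\mathrm{gr}\,\bar V$ is free of rank one over $k[\mathrm{in}\,\Pi^{\pm1}]$, so $\bar C$ lies in this graded field. Let $a$ be the order of $\mu$ modulo $\frac1d\mathbb Z$. Then $\bar C^a$ lies in $\mathrm{gr}\,\bar{\mathbf E}_\phi$. Choose $g$, of degree $<d$, whose value at $\gamma$ is a unit with leading term reducing to $-\bar C^a$. By 1.3 Proposition, $\phi^+=\phi^a+g$ is a branch.

Choose a homogeneous basis $(x_h)$ of $\mathrm{gr}\,\bar V$ over $(\mathrm{gr}\,\bar{\mathbf E}_\phi)[\bar C]$. Lift the $\bar C^ix_h$, $i<a$, to an orthogonal $\mathbf E_\phi$-basis of $V$. This makes $V$ a normed $\mathbf E_{\phi^+}$-module, for which the matrix in (2.1.1) has leading term $\bar C$ modulo $p$. By (2.5.1) and (2.1.2), the character $\theta_{\phi^+}|H^j$ lies in $\mathcal X$ and agrees with $\theta$ on $1+\bar B\cap\mathfrak p^j$. The two are therefore conjugate on $H^j$. ∎

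**Corollary.** *Every totally ramified endo-class is of the form $\Theta_f$. Two distinct ones can be written $\Theta_{f_1}$, $\Theta_{f_2}$, with $(f_1,f_2)$ regular.*

*Proof.* Start with $\phi=X$ and iterate. The distance decreases in $\frac1n\mathbb Z$, so it reaches zero.

For two endo-classes, make the same choices for as long as possible. Let $\phi$ be the last common branch, at distances $s_1\ge s_2$ from them. For $\nu_{s_1}$, the leading term of $f_1$ is a power of $Y^a+\mathrm{in}\,g_1$. That of $f_2$ is a power of $Y$, or of $Y^a+\mathrm{in}\,g_2$ with $\mathrm{in}\,g_2\not\equiv\mathrm{in}\,g_1\pmod p$. These leading terms are comaximal. So the resultant is a unit and the distance is $s_1>0$. ∎

## 3. Local constants of pairs

We compute Shahidi's local coefficient on a vector adapted to the cyclic datum $\mathbf F[X]/(f_1f_2)$.

**3.1.** Take a generic datum. By 2.3 Proposition (3), the radical of the form $\langle\ ,\ \rangle$ on $J/H$ is $Z/H$, where $Z=H\,(J\cap\bar{\mathfrak t})$. A *Lagrangian* is a subgroup $L\supset Z$ such that $L/Z$ is a maximal isotropic $k$-subspace of $J/Z$. The function $\theta$ is a character of $L$. It induces the unique irreducible representation $\eta$ of $J$ containing $\theta|Z$.

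A *Lagrangian vector*, in any smooth representation of $J$, is a non-zero $(L,\theta)$-eigenvector for some $L$. It generates a copy of $\eta$. Lagrangian functionals on $\eta$ are defined likewise.

**Lemma.** *If $w,w'$ are Lagrangian vectors in $\eta$ and $\lambda,\lambda'$ are Lagrangian functionals, then $\lambda(w)\ne0$ and*
$$\lambda(w)\,\lambda'(w')\equiv\lambda(w')\,\lambda'(w).$$

*Proof.* The operator $\theta(x)^{-1}\eta(x)$ depends only on $x\in J/Z$, and has trace zero unless $x\in Z$. Its average over $L$ is a projector $e_L$ of rank one. By 2.4 Lemma, the trace of a product of such projectors is a positive rational multiple of
$$\sum\mathbf e\Big(\tfrac12\sum_{i<j}\langle x_i,x_j\rangle\Big),$$
summed over the $x_i\in L_i/Z$ with $\sum x_i=0$. This is a quadratic Gauss sum in odd characteristic, so it is non-zero and lies in $\Gamma$. With $e_1,\dots,e_4$ attached to $\lambda,w,\lambda',w'$, the quotient of the two sides is $\mathrm{tr}(e_1e_2e_3e_4)/\mathrm{tr}(e_2e_3)\,\mathrm{tr}(e_4e_1)$. ∎

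**3.2.** Suppose the datum is cyclic. Let $\mathfrak n\subset A$ consist of the maps that lower the degree of polynomials, and put $N=1+\bar{\mathfrak n}$. Define $\psi_N(1+y)=\psi(\mathrm{tr}\,\beta y)$. In any basis of monic polynomials of degrees $0,1,2,\dots$, this is the standard non-degenerate character of the upper triangular group $N$.

**Lemma.** *We have $\theta=\psi_N$ on $N\cap J$, and $(N\cap J)Z$ is a Lagrangian.*

*Proof.* In the basis of monomials in the keys, $\mathfrak n\cap B_l$ consists of the strictly upper triangular matrices over $\mathbf E_l$. The same holds for the graded algebras and their reductions, as $\mathrm{gr}\,\bar{\mathbf E}_l$ has no nilpotents. Subtracting leading terms by means of 2.3 Proposition (2), we see that $\bar{\mathfrak n}\cap\bar{\mathfrak J}$ is the reduction of $\sum_l\mathfrak n\cap B_l\cap A_{r_l/2}$. For $y\in\mathfrak n$ and $j\ge2$, we have $\mathrm{tr}(\beta y^j)=0$. This proves the first assertion.

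The form (2.3.2) is non-degenerate on $\mathrm{gr}\,\bar B_l/\mathrm{gr}\,\bar B_{l+1}$. For every $l\le i+1$, the intersection $\mathrm{gr}\,\bar{\mathfrak n}\cap\mathrm{gr}\,\bar B_l$ has rank $(\mathrm{rk}\,B_l-\mathrm{rk}\,V)/2$ over $k[t^{\pm1}]$. Its image in the quotient is therefore isotropic of half the rank, hence equal to its own orthogonal. In particular, this holds in the self-dual degree $r_l/2$. By the proof of 2.3 Proposition (3), $J/Z$ is the orthogonal sum over $l$ of these components. ∎

**3.3.** Let $f$ be a branch of degree $n$, and take $V=\mathbf E$ as in 2.5. Say that a cuspidal representation $\pi$ of $\mathrm{GL}_n(F)$ *has branch $f$* if its endo-class is $\Theta_f$. By [11], $\pi$ is then compactly induced from an extension $\Lambda$ of $\eta$ to $E^\times J$. These $\pi$ form a principal homogeneous space over the tame characters of $E^\times$.

For Lagrangian $w$ and $\lambda$, define
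$$\chi_\pi(z)=\lambda(\Lambda(z)w)/\lambda(w)\in\mathbb C^\times/\Gamma,\qquad z\in E^\times .$$
Both $\Lambda(z)w$ and $\lambda\circ\Lambda(z)$ are Lagrangian. So 3.1 Lemma shows that $\chi_\pi$ is independent of the choices, and hence a homomorphism. On $F^\times$ it is the central character. On units it agrees with the character
$$\chi_f(z)=\mathbf e\big(\mathrm{ct}\,\mathrm{tr}(\beta\log z)\big)=\mathbf e\big(\mathrm{Res}\,\log z\cdot\beta\,dt/t\big),$$
which is computed on any lift of $z$ to $\mathbf E^\times$.

A *presentation* is a pair $b=(f,\chi)$, where $\chi:E^\times\to\mathbb C^\times/\Gamma$ is a homomorphism agreeing with $\chi_f$ on units. It presents $\pi$ and ${}^L\pi$ if $\pi$ has branch $f$ and $\chi=\chi_\pi$. By unramified twisting, every presentation occurs. We say that $\pi$ is *normalized* if $\chi_\pi=\chi_f$.

For presentations $b_1,b_2$ on a regular pair, let $\Xi(b_1,b_2)$ be the right hand side of (B). For normalized presentations, $\Xi(b_1,b_2)=\mathbf e(S(f_1,f_2))$, where
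$$S(f_1,f_2)=\mathrm{ct}\sum_{f_1(\alpha_1)=f_2(\alpha_2)=0}(\alpha_1-\alpha_2)\big(1-\log(\alpha_1-\alpha_2)\big). \tag{3.3.1}$$

**Theorem.** *If $b_i$ presents $\pi_i$ and $(f_1,f_2)$ is regular, then*
$$\varepsilon(\pi_1\times\check\pi_2)\equiv\Xi(b_1,b_2),\qquad\mathrm{sw}(\pi_1\times\check\pi_2)=-n_1v(f_2(\beta_1)).$$

The proof occupies the rest of the section.

**3.4.** We first move the type of each $\pi_i$ to a larger radius.

**Lemma 1.** *Consider generic data with fixed $V$ and $\beta$, whose norm and radius vary continuously with a real parameter $x$. For $x'$ near $x$, we have $H_x\subset H_{x'}\subset J_{x'}\subset J_x$. If $L'$ is a Lagrangian of $J_{x'}$, then $L'Z_x$ is a Lagrangian of $J_x$.*

*Proof.* Given $\epsilon>0$, the definition (2.3.1) gives $\mathfrak J_x(a+\epsilon)\subset\mathfrak J_{x'}(a)\subset\mathfrak J_x(a-\epsilon)$, for $x'$ near $x$. The jumps of $\mathfrak J_x(\cdot)$ are discrete, and the inclusions follow. Write $L'=1+\mathfrak L'$. By 2.3 Proposition (3), $\mathfrak L'+\bar{\mathfrak t}$ is its own orthogonal in $\bar A$. Its intersection with $\bar{\mathfrak J}_x$ is therefore maximal isotropic. ∎

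Let $\pi$ have presentation $(f,\chi)$, and let $\lambda$ be a non-zero Whittaker functional for $(N,\psi_N)$. For $\rho>0$, the module $\mathbf E$ with norm $\nu_\rho$ is a cyclic datum for the key of radius $\rho$. Write $J_\rho$ for its group.

**Lemma 2.** *Let $z\in\mathbf E^\times$ shift each norm $\nu_{\rho'}$, $0<\rho'\le\rho$, by a constant. There is a Lagrangian vector $w$ for $J_\rho$ in $\pi$ such that $\lambda(w)\ne0$ and*
$$\lambda(\pi(z)^{-1}w)\equiv\chi(z)^{-1}\lambda(w).$$

*Proof.* Call $x\in(0,\rho]$ good if the assertion holds for $J_x$. By 3.2 Lemma, $\Lambda$ contains $\psi_N$ on $N\cap E^\times J=N\cap J$. Mackey's formula and the uniqueness of $\lambda$ show that $\lambda$ is non-zero on $\Lambda$. It is thus a Lagrangian functional there, and all small $x$ are good.

Suppose $x$ is good, with vector $w$. On the copy of $\eta$ generated by $w$, both $\lambda$ and $\lambda\circ\pi(z)^{-1}$ are Lagrangian functionals. By 3.1 Lemma, every Lagrangian vector in this copy serves as well as $w$. Take one for a group $L'Z_x$, as in Lemma 1. This shows that all $x'$ near $x$ are good.

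Finally, suppose good points $x'<x$ tend to $x$. The group $J_x\cap\bar{\mathfrak t}$ consists of the $1+g(\beta)$ with $\deg g<n$ and $\nu_x(g)\ge x/2$. It shrinks as $x$ grows, because the $p_j$ remain orthogonal and the numbers $\nu_x(p_j)$ do not increase. So $Z_x\subset Z_{x'}$ for $x'$ near $x$. A Lagrangian of $J_{x'}$ is then one of $J_x$, and $x$ is good. ∎

**3.5.** Let $\rho$ be the distance between $f_1$ and $f_2$. By 1.4 Lemma, $V=\mathbf F[X]/(f_1f_2)$ is a cyclic datum of radius $\rho$. It is the orthogonal sum of the cyclic data $V_i=\mathbf F[X]/(f_i)$, where $V_1=f_2V$ and $V_2=f_1V$. The same lemma shows that 3.4 Lemma 2 applies to $\pi_1$ with $z_1=f_2(\beta_1)$, and to $\pi_2$ with $z_2=f_1(\beta_2)$. Let $w_1,w_2$ be the resulting vectors.

Let $P=MU$ and $P'=MU'$ be the stabilizers of $\bar V_1$ and $\bar V_2$ in $\mathrm{GL}(\bar V)$. Let $I$ and $I'$ be obtained from $\pi_1\otimes\pi_2$ by normalized induction from $P$ and $P'$. For now, replace $\pi_1$ by $\pi_1|\det|^s$, with $\mathrm{Re}\,s$ large. The operator
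$$\mathcal T:I\to I',\qquad\mathcal T\varphi(g)=\int_{U'}\varphi(ug)\,du,$$
is then defined, and the central characters satisfy $\omega_1(t)\ne\omega_2(t)$. Measures are self-dual, so all volumes below lie in $\Gamma$.

Add a real number $x$ to the norm of $V_1$. This gives generic data, with groups $J_x$. The group $J_x\cap M$ does not depend on $x$, and $w=w_1\otimes w_2$ is an eigenvector for a Lagrangian $L_M$ of it. As $x$ grows, $J_x\cap U$ grows and $J_x\cap U'$ shrinks. The function $\theta$ is trivial on both.

For $x$ outside a discrete set, the group $(J_x\cap U)L_M(J_x\cap U')$ is a Lagrangian of $J_x$ and is locally constant in $x$. List these groups in order as $L_j$, $j\in\mathbb Z$. By 3.4 Lemma 1, $L_{j-1}$ and $L_j$ are Lagrangians of a common $J_x$.

Let $\varphi_j\in I$ be the $(L_j,\theta)$-eigenvector with support $PL_j$ and value $w$ at $1$. Define $\varphi'_j\in I'$ in the same way.

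**Lemma.** *We have $\mathcal T\varphi_j=\mathrm{vol}(L_j\cap U')\,\varphi_j'$.*

*Proof.* On $(L_j,\theta)$-eigenvectors, the projector $e_{L_{j-1}}$ is the average over $L_{j-1}\cap U'$. It is injective, by 3.1 Lemma. These groups exhaust $U'$ as $j$ decreases. The $(L_j,\theta)$-eigenvectors of $I'$ therefore inject into the Jacquet module $I'_{U'}$.

Let $J_x$ contain $L_{j-1}$ and $L_j$ as Lagrangians. Consider the $(H_x,\theta)$-eigenvectors in $I'$ that are supported on $P'J_x$ and, on $J_x$, take values in the $(J_x\cap M)$-span of $w$. They form the representation induced from $(L_{j-1},\theta)$, which is irreducible. It contains $\varphi'_j$ and $\varphi'_{j-1}$. Comparing values at $1$ gives $e_{L_{j-1}}\varphi'_j=\varphi'_{j-1}$. All the $\varphi'_j$ thus have the same image in $I'_{U'}$.

The central element $\zeta=(t,1)$ of $M$ shifts the sequence $(L_j)$. So this common image is an eigenvector for $\zeta$, with normalized eigenvalue $\omega_1(t)$. The image of $\mathcal T\varphi_j$ has the same property, because $\varphi_j$ is supported in the open cell $PU'$.

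The composition factors of $I'_{U'}$ are $\pi_1\otimes\pi_2$ and, if $n_1=n_2$, also $\pi_2\otimes\pi_1$. Since $\omega_1(t)\neq\omega_2(t)$, evaluation at $1$ is injective on the $\omega_1(t)$-eigenspace. Finally, $\mathcal T\varphi_j(1)=\mathrm{vol}(L_j\cap U')\,w$. ∎

**3.6.** An ordered basis $\mathcal B$ defines a triangular unipotent group with a standard character $\psi_{\mathcal B}$. Choose Whittaker functionals $\lambda_{i,\mathcal B}$ on $\pi_i$, for all bases of $\bar V_i$, such that $\lambda_{i,g\mathcal B}=\lambda_{i,\mathcal B}\circ\pi_i(g)^{-1}$. Write $\lambda_i$ for the one attached to the basis $1,X,X^2,\dots$.

Jacquet's integral gives a similar family $\lambda_{\mathcal B}$ on $I$. Suppose that the last $n_1$ vectors of $\mathcal B$ form a basis $\mathcal B_1$ of $\bar V_1$, and that the first $n_2$ project to the basis $\mathcal B_2$ of $\bar V_2$. Let $N^\circ$ be the unipotent radical of the stabilizer of the span of these first $n_2$ vectors. Up to a power of $q^{1/2}$,
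$$\lambda_{\mathcal B}(\varphi)=\int_{N^\circ}\lambda^\circ(u\varphi)\,\psi_{\mathcal B}(u)^{-1}du,\qquad\lambda^\circ(\varphi)=(\lambda_{1,\mathcal B_1}\otimes\lambda_{2,\mathcal B_2})(\varphi(1)). \tag{3.6.1}$$
Interchanging the indices, we get $\lambda'_{\mathcal B}$ on $I'$. Shahidi's theorem ([28] 5.1; see [17] for positive characteristic) says that, up to sign and a power of $q^{1/2}$,
$$\lambda_{\mathcal B}=\gamma(\pi_1\times\check\pi_2,0,\psi)\ \lambda'_{\mathcal B}\circ\mathcal T. \tag{3.6.2}$$

Put $J=J_0$, and choose $j$ so that $L_j$ is a Lagrangian of $J$. We evaluate (3.6.1) on $\varphi_j$, for the basis
$$\mathcal B=(1,X,\dots,X^{n_2-1},\ f_2,Xf_2,\dots,X^{n_1-1}f_2).$$

Let $\mathrm{pr}$ be the projector of $V$ onto $f_2V$, along the polynomials of degree $<n_2$. It lies in $A_0$, because $\mathrm{in}\,f_2$ is monic. The commutator $[\mathrm{pr},\beta]$ kills $f_2V$. It takes a polynomial $g$ of degree $<n_2$ to $\mathrm{lc}_{f_2}(g)f_2$. By (1.2.1), it therefore lies in $A_{-\rho}$. The definition (2.3.1) now shows that $\mathfrak J$ is stable under multiplication by $\mathrm{pr}$ on either side. Hence $J=(J\cap P)(J\cap N^\circ)$, and $N^\circ\cap PJ=N^\circ\cap J$.

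The vector $\varphi_j$ generates a copy of $\eta$, consisting of functions supported on $PJ$. On this copy, $\lambda^\circ$ is a Lagrangian functional: it is invariant under $J\cap U$, and 3.2 Lemma applies to each $V_i$. Let $\varphi_N$ be the Lagrangian vector in this copy for $(N\cap J)Z$. By (3.6.1),
$$\lambda_{\mathcal B}(\varphi_N)\equiv\mathrm{vol}(N^\circ\cap J)\,\lambda^\circ(\varphi_N)\ne0.$$
So $\lambda_{\mathcal B}$ is also a Lagrangian functional, and 3.1 Lemma gives
$$\lambda_{\mathcal B}(\varphi_j)\equiv\lambda^\circ(\varphi_j)=\lambda_1(\pi_1(z_1)^{-1}w_1)\,\lambda_2(w_2)\equiv\chi_1(z_1)^{-1}\lambda_1(w_1)\lambda_2(w_2).$$

Let $\mathcal B_0=(1,X,\dots,X^{n_1+n_2-1})$. Then $\mathcal B=u\mathcal B_0$, where $u\in N$ and $\psi_N(u)=\psi(-n_1\mathrm{tr}\,\beta_2)$. Therefore
$$\lambda_{\mathcal B_0}(\varphi_j)\equiv\psi(-n_1\mathrm{tr}\,\beta_2)\,\chi_1(z_1)^{-1}\lambda_1(w_1)\lambda_2(w_2).$$
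By symmetry,
$$\lambda'_{\mathcal B_0}(\varphi'_j)\equiv\psi(-n_2\mathrm{tr}\,\beta_1)\,\chi_2(z_2)^{-1}\lambda_1(w_1)\lambda_2(w_2).$$

Combine these with (3.6.2) and 3.5 Lemma, and undo the twist by $|\det|^s$. For large $\mathrm{Re}\,s$, we get
$$\gamma(\pi_1\times\check\pi_2,s,\psi)\equiv\Xi(b_1,b_2)\,q^{sn_1v(z_1)}.$$
The quotient of $\gamma$ by $q^{sn_1v(z_1)}$ is a rational function of $q^{-s}$ taking only countably many values on an open set. It is therefore constant. So $\gamma$ is a monomial, the $L$-factors are trivial, and $\gamma=\varepsilon$. This proves 3.3 Theorem, and with it Theorem 2. ∎

## 4. Tame operations

We record how presentations behave under twisting and tame change of base field. Theorem 2 controls the unramified ambiguity.

**4.1.** Suppose that $f(X)$ and $f(X-c)$ are branches, where $c\in\mathbf F$. Let $\xi$ be the character $z\mapsto\mathbf e(\mathrm{ct}\,c\log z)$ of $F^\times$. Adding $c$ to $\beta$ leaves $\mathfrak J$ and $\mathfrak H$ unchanged, and multiplies $\theta$ by $\xi\circ\det$. Hence:

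**Lemma.** *If $(f,\chi)$ presents $\sigma$, then $(f(X-c),\ \chi\cdot\xi\circ\mathrm N_{E/F})$ presents $\xi\otimes\sigma$.*

**4.2.** Take $T/F$, $\ell$ and $f^T$ as in 1.5. Constructions over $T$ use its chosen prime element.

**Proposition.**

1. *If $\ell$ is prime to $n$ and $(f,\chi)$ presents $\sigma$, then $(f^T,\chi\circ\mathrm N_{E^T/E})$ presents $\sigma|\mathcal W_T$.*
2. *If $T\subset E$ and $(f^T,\chi)$ presents $\sigma_1$, then $(f,\chi)$ presents $\mathrm{Ind}_{T/F}\,\sigma_1$.*

*Proof.* View $V=\mathbf E^T$ as a normed $\mathbf E$-module. By (2.3.1), the lattice $\mathfrak H$ formed over $\mathbf T$ is contained in the one formed over $\mathbf F$. Transitivity of traces shows that $\theta_f$ restricts to $\theta_{f^T}$. By the definition of lifting in [2], $\Theta_{f^T}$ is thus a lift of $\Theta_f$. Now (F3) and a count of dimensions show that the restricted or induced representation is irreducible, with the stated branch.

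Let $\sigma$ over $F$ and $\sigma_1$ over $T$ be related in either way. After an unramified twist, we may assume that $\sigma$ is normalized, and we must show that $\sigma_1$ is too. Write $\chi_{\sigma_1}=\xi\chi_{f^T}$, with $\xi$ trivial on units. Comparing determinants gives $\xi(t)=1$. As $\mathbb C^\times/\Gamma$ has no torsion prime to $p$, it is enough to prove $\xi(\phi(\beta))=1$ for every proper key $\phi$. We argue by induction on $n$, treating the unramified extensions first.

Let $\tau$ be normalized with branch $\phi$, and put $h=[E^T:E]$. The induction constants of $T/F$ lie in $\Gamma$. Replacing $\psi\circ\mathrm{Tr}_{T/F}$ by our character of $T$ also changes nothing modulo $\Gamma$. Hence
$$\varepsilon(\sigma_1\otimes\check\tau|\mathcal W_T)\equiv\varepsilon(\mathrm{Ind}\,\sigma_1\otimes\check\tau)\equiv\varepsilon(\sigma\otimes\check\tau)^h\equiv\mathbf e\big(hS(f,\phi)\big). \tag{4.2.1}$$
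In case (1), the middle step uses [13] 4.6: if $\varrho$ has no tame component and $\kappa$ is tame, then $\varepsilon(\varrho\otimes\kappa)/\varepsilon(\varrho)^{\dim\kappa}$ is a value of $\det\kappa$. Here $\kappa=\mathrm{Ind}\,1$, so that value is $\pm1$.

We now compute the left side of (4.2.1) over $T$. If $\ell$ is prime to $\deg\phi$, then $\tau|\mathcal W_T$ is normalized with branch $\phi^T$, by induction. Otherwise, by induction, we may take $\tau=\mathrm{Ind}_{T'/F}\,\tau_1$, where $T'\subset\bar{\mathbf E}_\phi$ has degree $\ell$ and $\tau_1$ is normalized. The factors $T_j$ of $T\otimes_FT'$ are unramified over both $T$ and $T'$. Mackey's formula gives $\tau|\mathcal W_T=\bigoplus\mathrm{Ind}_{T_j/T}(\tau_1|\mathcal W_{T_j})$, and the unramified case applies to $\sigma_1$ and $\tau_1$ over each $T_j$.

In either case, 3.3 Theorem gives $\xi(\phi(\beta))^{-1}$ times the exponential of a sum (3.3.1). This sum runs over the roots of $f^T$ and the elements $\ell\gamma$ with $\phi(\gamma)=0$. The roots of $f$ are conjugate under automorphisms that preserve constant terms, so they all contribute equally. The exponential is therefore $\mathbf e(hS(f,\phi))$. Comparison with (4.2.1) completes the proof. ∎

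## 5. The local Fourier transform

We prove two identities for local constants, and then the same two identities for the expression $\Xi$.

**5.1.** Identify $\mathbb C$ with an $\ell$-adic coefficient field, for some $\ell\neq p$. Let $\mathcal L(h)$ be the Artin–Schreier sheaf with trace function $\mathbf e(h)$. Define $\mathcal F$ using the kernel $\mathcal L(ty)$, with $\hat t=1/y$.

We use the following facts from [22] 2.3–2.4. The functor $\mathcal F$ is an equivalence onto the representations with all slopes $<1$, both over $k$ and over $\bar k$. It commutes with unramified twists and with extension of $k$. It takes dimension $n$ and Swan conductor $m$ to dimension $n+m$ and Swan conductor $m$. It fixes the trivial character. For irreducible $\tau$, the transform of $\check\tau$ with the inverse kernel is $(\mathcal F\tau)^\vee$, up to Tate twist.

For $a\in k^\times$, the sheaf $\mathcal L(ay)$ defines the character $\xi_a(z)=\mathbf e(\mathrm{Res}\,(a/\hat t)\,dz/z)$ of $\hat F^\times$. It has the presentation $b_a=(X-a/\hat t,\ \xi_a)$.

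**Proposition.** *Let $\sigma$ be irreducible, with Swan conductor $m>0$. Let $\tau$ be irreducible with Swan conductor $m'$, and either trivial or such that $m'>0$. Suppose that $\sigma$ and $\tau$ are disjoint on inertia. Then*
$$\mathrm{sw}(\mathcal F\sigma\otimes(\mathcal F\tau)^\vee)=\mathrm{sw}(\sigma\otimes\check\tau)+mm', \tag{5.1.1}$$
$$\varepsilon(\mathcal F\sigma\otimes(\mathcal F\tau)^\vee)\equiv\varepsilon(\sigma\otimes\check\tau)\,\varepsilon(\sigma)^{m'}\varepsilon(\check\tau)^m, \tag{5.1.2}$$
$$\varepsilon(\mathcal F\sigma\otimes\xi_a^{-1})\equiv\varepsilon(\sigma)\det\sigma(1-a/t)^{-1}. \tag{5.1.3}$$

*Proof.* Let $\mathcal U$ be a lisse sheaf on $\mathbb G_m$. Suppose it is tame at one end, and that its local representation $\varrho$ at the other end has no inertia invariants. Then $R\Gamma_c(\mathbb G_m,\mathcal U)$ has Euler characteristic $-\mathrm{sw}(\varrho)$. Apply the product formula [22] (3.2.1.1) with the invariant differential. The tame end contributes Gauss sums, signs and powers of $q$; no Frobenius eigenvalue enters, because the differential has a simple pole. Hence
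$$\det\big(\mathrm{Frob},R\Gamma_c(\mathbb G_m,\mathcal U)\big)^{-1}\equiv\varepsilon(\varrho). \tag{5.1.4}$$
This also holds for the constant sheaf.

By [20], $\sigma$ extends to a lisse sheaf $\mathcal V$ on $\mathbb G_m$ that is tame at $\infty$. Let $\mathcal G$ be the virtual sheaf on the $y$-line with stalks $-R\Gamma_c(\mathbb G_m,\mathcal V\otimes\mathcal L(ty))$. By stationary phase [22] 2.3, it is a lisse sheaf on $y\neq0$, tame at $0$, with local representation $\mathcal F\sigma$ at $\infty$. Its stalk at $0$ has rank $m$ and, by (5.1.4), determinant congruent to $\varepsilon(\sigma)$. Define $\mathcal V'$ and $\mathcal G'$ from $\check\tau$ with the inverse kernel, taking $\mathcal V'$ constant if $\tau$ is trivial.

The trace functions satisfy the Plancherel and inversion formulas over every finite extension of $k$. So, as virtual Frobenius modules,
$$R\Gamma_c(\mathbb A^1,\mathcal G\otimes\mathcal G')=R\Gamma_c(\mathbb G_m,\mathcal V\otimes\mathcal V')(-1),\qquad R\Gamma_c(\mathbb A^1,\mathcal G\otimes\mathcal L(-ay))=-\mathcal V_a(-1).$$
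Separate the point $y=0$ on the left. Taking ranks and determinants in the first identity gives (5.1.1) and (5.1.2). The second gives $\varepsilon(\mathcal F\sigma\otimes\xi_a^{-1})\equiv\varepsilon(\sigma)\det(\mathrm{Frob},\mathcal V_a)$. Global reciprocity, applied to the function $1-a/t$, shows that this last determinant is $\det\sigma(1-a/t)^{-1}$. ∎

**5.2.** For a presentation $b=(f,\chi)$ with $f\ne X$, define $\hat\chi$ as in part 5 of the introduction. In $\mathbf E$,
$$\beta\,d\hat t/\hat t=\beta\,dt/t-d\beta. \tag{5.2.1}$$
Since $-\mathrm{Res}\,\log z\,d\beta=\mathrm{Res}\,\beta\,dz/z$ for principal units $z$, the pair $\hat b=(\hat f,\hat\chi)$ is a presentation over $\hat F$. Let $\mathbf 1=\hat{\mathbf 1}=(X,1)$ be the presentation of the trivial character, and put $\Xi(\mathbf 1,\mathbf 1)=1$.

**Proposition.** *Let $b_1,b_2$ be presentations, with $f_1\ne X$. Suppose either that $b_2=\mathbf 1$, or that $f_2\neq X$ and $(f_1,f_2)$ and $(\hat f_1,\hat f_2)$ are regular. Then*
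$$\Xi(\hat b_1,\hat b_2)=\Xi(b_1,b_2)\,\Xi(b_1,\mathbf 1)^{m_2}\,\Xi(\mathbf 1,b_2)^{m_1},$$
$$\Xi(\hat b_1,b_a)=\Xi(b_1,\mathbf 1)\,\chi_1(1-a/t)^{-1}.$$

*Proof.* For distinct branches $g_1,g_2$ over $R((\hat t))$, with roots $\alpha_1,\alpha_2$,
$$\mathrm{Res}\,\alpha_1\frac{dg_2(\alpha_1)}{g_2(\alpha_1)}=\mathrm{Res}\,\alpha_2\frac{dg_1(\alpha_2)}{g_1(\alpha_2)}. \tag{5.2.2}$$
Indeed, on taking traces, the difference becomes the residue of the exact form $\sum d(\alpha_1-\alpha_2)$.

By (5.2.1), the constant term of the trace of $\beta_i$ is the same over $\mathbf F$ and over $R((\hat t))$. For $b_2=\mathbf 1$, the first identity now follows from $\hat\chi_1(\beta_1)=\chi_1(\beta_1)$.

Otherwise, (5.2.2) lets us replace $\hat\chi_i$ by $\chi_i$ in $\Xi(\hat b_1,\hat b_2)$. Substitute $\hat f_2=\Upsilon_{f_2}^{-1}X^{m_2}f_2$. On $\mathbf E_{f_1}$ we have $\beta_1\,dt/t=dt/\hat t$, while $\log\Upsilon_{f_2}$ is divisible by $\hat t$. So $\chi_1(\Upsilon_{f_2})=1$, and likewise $\chi_2(\Upsilon_{f_1})=1$. Collecting terms, with $\deg\hat f_i=n_i+m_i$, gives the first identity.

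For the second, $\beta_1-a/\hat t=\beta_1(1-a/t)$ is a unit. By (5.2.2), the value of $\xi_a$ cancels the residue factor in $\hat\chi_1$. ∎

The hypothesis on $(\hat f_1,\hat f_2)$ is automatic when $(f_1,f_2)$ is regular. By (1.6.1), $\hat f_2(\beta_1)$ is then a unit, and its valuation is negative, because that of $f_2(\beta_1)$ is. If the distance between the $\hat f_i$ were not positive, 1.2 would show that they have the same degree and slope. They would then have Swan conductors and degrees $(m,n)$ in common, and $\mathrm{ord}\,\hat f_2(\beta_1)\ge\mathrm{ord}\,\hat f_1'(\beta_1)$. The monomials of 1.6 give $\mathrm{ord}\,\hat f_1'(\beta_1)=\mathrm{ord}\,f_1'(\beta_1)-m^2$. So $v(f_2(\beta_1))\ge\delta(f_1)$, and (1.2.1) at radius $0$ would give a root of $f_2$ in $D(\beta_1,0)$. This contradicts regularity.

## 6. Comparison

We prove Theorem 3. The main point is that the numbers $\mathbf e(S(f,\cdot))$, tested on branches of smaller degree, separate nearby endo-classes.

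**6.1.** Let $f$ and $f^*$ be branches of degree $n$, both arising from $(\phi,r)$, with $e=n/d>1$. Suppose we are in one of the following two cases.

* (a) $f^*=f+g$, where $\deg g<n$ and $g(\beta)$ is a unit of valuation $\delta(f)-s$, with $0<s<r$.
* (b) The coefficients of 1.3 satisfy $\mathrm{in}\,g_0^*=\zeta\,\mathrm{in}\,g_0$, where $\zeta\in R^\times$ and $\zeta\not\equiv1\pmod p$. In this case, put $s=r$.

**Lemma.** *After a finite extension of $k$, there are branches $f_j\ne X$ of degree $<n$, and signs $\epsilon_j$ of sum zero, with the following properties. The $f_j(\beta)$ and $f_j(\beta^*)$ are units whose valuation does not depend on $j$. The number*
$$\Delta=\sum_j\epsilon_j\big(S(f^*,f_j)-S(f,f_j)\big)$$
*satisfies $\mathbf e(\Delta)\ne1$.*

*Proof.* Put $\mu=v(\phi(\beta))$ and $M=ns$. For a sign $\iota=\pm1$, let $a$ be the integer with $0<a<e$ and $a\mu+\iota/n\in\frac1d\mathbb Z$. Let $h$ be the monomial $t^ip_j$, $j<d$, having this valuation. Put
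$$x=(h/\phi^a)^\iota,\qquad f_\kappa=\phi^a+\kappa^\iota h,\qquad\kappa\in R^\times.$$
Thus $x(\beta)$ is a unit of valuation $1/n$. Up to a constant and a factor independent of $\kappa$, the polynomial $f_\kappa$ equals $1+\kappa x$. Its values at $\beta$ and $\beta^*$ are units.

The integer $d\,v(h)$ is prime to $a$. So $f_\kappa$ arises from $(\phi,r-\iota/an)$, and is a branch provided this radius lies in $(0,r^+(\phi))$. For $\iota=1$, that holds when $nr>1$. For $\iota=-1$, it can fail only if $a=1$ and the radius equals $r^+(\phi)$. In that event, $f_\kappa$ is obtained from $\phi$ by changing the leading coefficient of its own $g_0$, or of its root if $d=1$. It is then a branch unless $\kappa$ lies in one excluded residue class.

We take $f_j=f_{\kappa_j}$, where
$$Q(x)=\prod_j(1+\kappa_jx)^{\epsilon_j}\equiv1+cx^M\pmod{x^{M+1}},\qquad c\in R^\times.$$
We first show that, for a suitable $\iota$, we have $\Delta=c\Delta_0$, with $\Delta_0\in K\smallsetminus pR$ independent of $Q$.

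Define
$$\Phi(X)=\sum_j\epsilon_j\sum_{f_j(\alpha)=0}(X-\alpha)\big(1-\log(X-\alpha)\big).$$
Then $\Delta=\mathrm{ct}\big(\sum\Phi(\beta^*)-\sum\Phi(\beta)\big)$, with the sums taken over all roots. Fix a root $\gamma$ of $\phi$, put $z=X-\gamma$, and work on the circle $v(z)=-r$. This circle contains $e$ roots of each of $f$ and $f^*$. It contains no root of any $f_j$, and all the $f_j$ have the same number of roots inside it.

By 1.2, the leading term of $x$ on the circle is a monomial in $z$ of degree $-\iota a$. So $\log Q(x)=\sum c_iz^i$, where every term has valuation $>s$ except the one of index $i_0=-\iota aM$. That one has the same leading term as $cx^M$. Expand each $\log(X-\alpha)$ in powers of $z$ or $z^{-1}$. The function $\Phi$ becomes a Laurent series plus a multiple of $\log z$, with formal derivative $-\log Q(x)$. Therefore
$$\Phi=\text{constant}-c_{-1}\log z-\sum_{i\ne-1}\frac{c_iz^{i+1}}{i+1}. \tag{6.1.1}$$

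In case (a), we have $nr>1$ and we take $\iota=1$. The branch $f^*$ arises from $(f,s)$. Its roots therefore pair off with those of $f$, and $\beta^*-\beta$ has the leading term of $-g(\beta)/f'(\beta)$. By (6.1.1), $\Phi(\beta^*)-\Phi(\beta)$ has the leading term of $-(\beta^*-\beta)\,c\,x(\beta)^M$, which has valuation zero. So (1.1.1) gives
$$\Delta=c\cdot\mathrm{ct}\,\mathrm{lc}_f\big(x(\beta)^Mg(\beta)\big)\in cR^\times .$$

In case (b), consider the function $x^M\phi/p_{d-1}$. Its value at $\beta$ is a unit of valuation zero, with constant term $y$, say. The function is $\phi^{i_0+1}$ times a monomial in polynomials of degree $<d$. It follows that $i_0+1=ej_\iota$, for an integer $j_\iota$, and that the constant term at $\beta^*$ is $\zeta^{j_\iota}y$. By (1.1.1), $\beta-\gamma$ has the leading term of $\phi(\beta)/(d\cdot p_{d-1}(\beta))$. If $j_\iota\ne0$, the formula (6.1.1) thus gives
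$$\Delta=-cy\,(\zeta^{j_\iota}-1)/j_\iota .$$
If $a$ is the exponent for $\iota=1$, that for $\iota=-1$ is $e-a$. So $ej_1=1-aM$ and $j_{-1}=j_1+M$, and these two integers are coprime. If $M=1$, then $j_{-1}=1$ and we take $\iota=-1$. If $M>1$, both signs are available, and one of them has $\zeta^{j_\iota}\not\equiv1\pmod p$. This proves the claim.

It remains to choose $Q$. Enlarging $k$, take $Q_0\in1+xR[x]$ of degree $M+1$, with unit leading coefficient, and $c_0\in R^\times$, such that $Q_0$ and $Q_0+c_0x^M$ are separable modulo $p$. Enlarge $k$ again so that both split over $R$. For $\kappa\in R^\times$, put
$$Q(x)=\big(Q_0(\kappa x)+c_0\kappa^Mx^M\big)/Q_0(\kappa x),$$
so that $c=c_0\kappa^M$. At most $2M+2$ residue classes of $\kappa$ are excluded. Choose $b\geq0$ so that $p^b\Delta_0$ is a unit. The Gauss sum $\sum_{\kappa\in k}\mathbf e(p^bc_0\kappa^M\Delta_0)$ has absolute value at most $Mq^{1/2}$. For large $q$, some permitted $\kappa$ therefore has $\mathbf e(\Delta)^{p^b}\ne1$. ∎

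**6.2.** We prove Theorem 3 by induction on $n=\deg f$, for all $k$ at once. Let $b=(f,\chi)$, and take any representation with presentation $\hat b$.

This representation has dimension $n+m$ and, by 3.3 Theorem, Swan conductor $m$. No non-trivial unramified twist fixes it, so it is irreducible on inertia. It is therefore of the form $\mathcal F\sigma$, where $\sigma$ has dimension $n$ and Swan conductor $m$, and is irreducible on inertia. The endo-class $\Theta$ attached to $\sigma$ is then totally ramified of degree $n$, by [11] (6.2.5). We show that $b$ presents $\sigma$.

**Lemma.**

1. *We have $\det\sigma\equiv\chi|F^\times$.*
2. *Let $b_2$ present $\tau$. Suppose that $\tau$ is trivial and $b_2=\mathbf 1$, or else that $f_2\ne X$, $\deg f_2<n$ and $f_2(\beta)$ is a unit. Then*
$$\varepsilon(\sigma\otimes\check\tau)\equiv\Xi(b,b_2),\qquad\mathrm{sw}(\sigma\otimes\check\tau)=-n\,v(f_2(\beta)).$$

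*Proof.* By induction, $\hat b_2$ presents $\mathcal F\tau$. So 3.3 Theorem, over $\hat F$, computes the left sides of (5.1.1)–(5.1.3). The conductor formula follows from (1.6.1). Compare (5.1.2) with 5.2 Proposition, first for trivial $\tau$. This gives $\varepsilon(\sigma)\equiv\Xi(b,\mathbf 1)$. The same comparison then gives (2) in general.

Likewise, (5.1.3) gives $\det\sigma(1-a/t)\equiv\chi(1-a/t)$, for $a\in k^\times$. By 4.2 Proposition, this holds over every finite extension of $k$. The norms of the elements $1-a/t$ generate the group of rational functions with value 1 at infinity. That group is dense in $F^\times$, and (1) follows. ∎

If $n=1$, part (1) says that $b$ presents $\sigma$.

**6.3.** Suppose $n>1$, and let $f$ arise from $(\phi,r)$, where $\phi$ is the last proper key. By (2.5.1), $\theta_f$ and $\theta_\phi$ agree on $H^{1+nr}$. They are not conjugate on $H^{nr}$, since their parameter fields there have different degrees ([11] (3.5.1)). So $\mathbb A(\Theta_f,\Theta_\phi)=r$.

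Let $\tau$ have branch $\phi$, with $\tau$ trivial if $\phi=X$. By 6.2 Lemma and 3.3 Theorem, $\mathrm{sw}(\sigma\otimes\check\tau)$ has the value it would have if $\sigma$ had branch $f$. So (F2) gives $\mathbb A(\Theta,\Theta_\phi)=r$. Hence $s=\mathbb A(\Theta,\Theta_f)\le r$.

Suppose that $s>0$. If $s<r$, apply 2.6 Proposition repeatedly, starting from $f$. This gives a branch $f^*$, with $\Theta=\Theta_{f^*}$, as in case (a) of 6.1. If $s=r$, start instead from $\phi$. We get $f^*$ arising from $(\phi,r)$, and we are in case (b). For, if $\zeta\equiv1\pmod p$, then (2.1.1) and (2.5.1) would make $\theta_f$ and $\theta_{f^*}$ agree on $H^{nr}$.

So $\sigma$ has a presentation $b^*=(f^*,\chi^*)$. By 4.2 Proposition, we may enlarge $k$. Take the $f_j$ from 6.1 Lemma, with normalized presentations $b_j$. By 6.2 Lemma and 3.3 Theorem, $\Xi(b,b_j)=\Xi(b^*,b_j)$ for all $j$. Multiply these relations with exponents $\epsilon_j$. The unramified factors $\chi/\chi_f$ and $\chi^*/\chi_{f^*}$ cancel, leaving $\mathbf e(\Delta)\in\Gamma$. As $\mathbf e(\Delta)$ has $p$-power order, it equals 1. This contradicts 6.1 Lemma.

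Thus $\Theta=\Theta_f$, and $\sigma$ has a presentation $(f,\xi\chi)$, with $\xi$ trivial on units. By 6.2 Lemma, $\xi$ is trivial on $t$ and on the values of the proper keys. So $\xi=1$, and $b$ presents $\sigma$.

We have shown that $\mathcal F^{-1}$ takes representations presented by $\hat b$ to representations presented by $b$. Up to unramified twist, exactly $q-1$ representations have branch $\hat f$, and exactly $q-1$ have branch $f$. The injection $\mathcal F^{-1}$ between these sets is therefore a bijection. This gives the converse, and completes the proof of Theorem 3. ∎

## 7. The Langlands parameter

We assemble the preceding results into a construction. The ring $\mathbf E$ stays fixed throughout, while the base field inside it changes.

**7.1.** Let $b=(f,\chi)$ be a presentation of degree $n$. Define a representation $\Sigma(b)$ of $\mathcal W_F$ by the following rules.

1. If $n=1$, then $\Sigma(b)$ is a smooth character of $F^\times$ lifting $\chi$.
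2. If $n$ has a prime factor $\ell\ne p$, take $T\subset E$ as in 1.5 and put
$$\Sigma(b)=\mathrm{Ind}_{T/F}\,\Sigma(f^T,\chi).$$
3. If $n=p^a>1$ and $v(\beta)\in\mathbb Z$, let $X-c$ be the first key and let $\xi$ be as in 4.1. Put
$$\Sigma(b)=\xi\otimes\Sigma\big(f(X+c),\ \chi\cdot(\xi\circ\mathrm N_{E/F})^{-1}\big).$$
4. If $n=p^a>1$ and $v(\beta)\notin\mathbb Z$, put
$$\Sigma(b)=\mathcal F^{-1}\Sigma(\hat b).$$

**Theorem.** *Let $p^a$ be the largest power of $p$ dividing $n$.*

1. *The recursion ends after at most $a$ uses of rule 4, and $b$ presents $\Sigma(b)$.*
2. *Suppose that $n=p^a$ and that $b$ presents $\pi$, with central character $\omega_\pi$. There is a unique $\Gamma$-valued character $\xi$ of $F^\times$ such that $\xi^n\det\Sigma(b)=\omega_\pi$, and*
$${}^L\pi=\xi\otimes\Sigma(b).$$

*Proof.* (1) Rule 2 removes the part of $n$ prime to $p$. In rule 3, the element $\beta-c$ is a unit of negative, non-integral valuation. So $f(X+c)$ is a branch, and rule 4 applies next. In rule 4, $p^a$ does not divide $m$, and hence does not divide $n+m$. The recursion therefore ends as stated. That $b$ presents $\Sigma(b)$ follows from 4.2 Proposition, 4.1 Lemma and Theorem 3.

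(2) The norm induces an isomorphism $E^\times/U_E^1\to F^\times/U^1_F$. By 3.3, two representations with presentation $b$ therefore differ by a twist with a $\Gamma$-valued tame character of $F^\times$. The determinant condition determines this character, because $\Gamma$ has no $p$-torsion. ∎

A totally wild cuspidal representation has a totally ramified endo-class of degree $p^a$, so it has a presentation by 2.6 Corollary. This proves Theorem 4.

**7.2.** Let $\Theta$ be an arbitrary endo-class over $F$. Let $T/F$ be the maximal tame subextension of a parameter field. Restricting a simple character to the centralizer of $T$ gives a totally wild lift $\Theta^T$ of $\Theta$ ([2], [7]). The field $T$ is again a field of Laurent series, so $\Theta^T=\Theta_f$ for a branch $f$ over it. From (F3) and 7.1 Theorem, we obtain the bijection (A) in full.

**Corollary.** *The orbit ${}^L\Theta$ is the $\mathcal W_F$-orbit of the irreducible representation $\Sigma(f,\chi_f)|\mathcal P_F$.*

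**7.3.** We end with a case that lies beyond the Carayol representations and their twists.

**Example.** Take $t=u^{p^2}(1+u)$ and $\beta=u^{-p}$. This defines a branch of degree $p^2$. Its proper keys are $X$ and $X^p-t^{-1}$, the second having value $u^{1-p^2}/(1+u)$. A representation $\pi$ with this branch has Swan conductor $p$. Let $\chi=\chi_\pi$.

Rule 4 gives $\hat t=u^{p^2+p}(1+u)$. Rule 2 then leads to the prime element $t_1=u^p(1+u)^{1/(p+1)}$, and replaces $\beta$ by $(p+1)\beta$. Rule 3 subtracts $(p+1)/t_1$, leaving
$$\beta_1=(p+1)\,u^{-p}\big(1-(1+u)^{-1/(p+1)}\big)=u^{1-p}+\cdots .$$
A second use of rule 4 gives $\hat t_1=t_1/\beta_1$, which has order $2p-1$ in $u$. The remaining extension is tame. Define
$$\xi(z)=\mathbf e(\mathrm{Res}\,t_1^{-1}dz/z)\ \text{ on }k((t_1))^\times,\qquad\chi_1(z)=\chi(z)\,\mathbf e(2\,\mathrm{Res}\,\beta_1\,dz/z)\ \text{ on }E^\times,$$
and lift $\chi_1$ to a character. Up to the twist fixed by the central character,
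$${}^L\pi=\mathcal F^{-1}\,\mathrm{Ind}_{k((t_1))/k((\hat t))}\Big(\xi\otimes\mathcal F^{-1}\,\mathrm{Ind}_{E/k((\hat t_1))}\,\chi_1\Big).$$
The two inductions are tame, of degrees $p+1$ and $2p-1$.
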